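# Liouville volume rigidity for Hitchin representations in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a closed surface of genus at least two. We prove that a Hitchin representation $\pi_1(S)\to \mathrm{PSL}_d(\mathbb R)$ has Liouville volume at least $(d-1)^2\pi^2|\chi(S)|$, with equality exactly on the Fuchsian locus. Bridgeman, Canary, Labourie and Sambarino proved this for $d=3$, and the question was open for $d\ge4$. More generally, we give an exact formula for the intersection number of the Liouville currents of two Hitchin representations, possibly of different ranks. It equals the Fuchsian value plus a sum of integrals of relative entropies over the triangles of a maximal lamination.

## 1. Introduction

Let $S=\mathbb H^2/\Gamma$ be a closed oriented hyperbolic surface, and write $\partial\Gamma=\partial\mathbb H^2$. Let $\iota_d:\mathrm{PSL}_2(\mathbb R)\to\mathrm{PSL}_d(\mathbb R)$ be the irreducible representation. A representation of $\Gamma$ is *$d$-Fuchsian* if it is conjugate to $\iota_d\circ j$ with $j$ discrete and faithful. It is *Hitchin* if it can be continuously deformed to a $d$-Fuchsian one. We write $\mathcal H_d(S)$ for the space of Hitchin representations up to conjugacy in $\mathrm{PGL}_d(\mathbb R)$.

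Each $\rho\in\mathcal H_d(S)$ has a *Liouville current* $\omega_\rho$, defined by Labourie's cross ratio [La2, BCLS]; see also [MZ]. Its intersection number with a closed curve $\gamma$ is the Hilbert length $\log(\lambda_1/\lambda_d)(\rho(\gamma))$, where $\lambda_1$ and $\lambda_d$ are the largest and smallest moduli of eigenvalues. Bridgeman, Canary, Labourie and Sambarino [BCLS] defined the *Liouville volume*
$$\operatorname{vol}_L(\rho)=i(\omega_\rho,\omega_\rho).$$

### Previous results

* For $d=2$, one has $i(\omega_\rho,\omega_\sigma)\ge\pi^2|\chi(S)|$, with equality if and only if $\rho=\sigma$. This is due to Thurston and Bonahon [Bo].
* For $d=3$, [BCLS] proves that $\operatorname{vol}_L(\rho)\ge4\pi^2|\chi(S)|$, with equality if and only if $\rho$ is $3$-Fuchsian.
* In every rank, a sharp bound for $i(\omega_\rho,\omega_\sigma)$ when $\sigma$ is *Fuchsian* can be deduced from the entropy rigidity theorem of Potrie and Sambarino [PS]; compare [CM].

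Whether volume rigidity holds for $d\ge4$ is asked in Canary's survey [Ca, §6]. The proof for $d=3$ uses Tholozan's theorem that the Hilbert length spectrum dominates a Fuchsian one [Th]. By an argument of Labourie, such domination fails for $d\ge4$ [LZ, Th]. Gupta [Gu] recently proved that every Hitchin representation dominates a self-dual one. This reduces the volume inequality to symplectic and orthogonal representations, which for $d\geq4$ need not be Fuchsian. To our knowledge, the sharp inequality was not known for any $d\ge4$.

### New results

**Theorem 1.** *Let $d,d'\ge2$, $\rho\in\mathcal H_d(S)$ and $\sigma\in\mathcal H_{d'}(S)$. Then*
$$i(\omega_\rho,\omega_\sigma)\ \ge\ (d-1)(d'-1)\,\pi^2|\chi(S)|.$$
*Equality holds if and only if $\rho$ and $\sigma$ are conjugate to $\iota_d\circ j$ and $\iota_{d'}\circ j$ for one and the same discrete faithful $j:\Gamma\to\mathrm{PSL}_2(\mathbb R)$.*

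Taking $\sigma=\rho$ answers the question.

**Corollary 2.** *For every $d\ge2$ and every $\rho\in\mathcal H_d(S)$,*
$$\operatorname{vol}_L(\rho)\ge(d-1)^2\pi^2|\chi(S)|,$$
*with equality if and only if $\rho$ is $d$-Fuchsian.*

Both statements follow from an exact formula for the difference between the two sides, Theorem 4 below.

### Method

The starting point is an idea of Bridgeman and Dumas [BD]. They cut a hyperbolic surface along a maximal lamination and express the length of a chord of an ideal triangle as half the logarithm of a cross ratio. They then integrate against Liouville measure. Each triangle contributes the same multiple of $\zeta(2)$, whatever the surface and the lamination.

Since this computation involves only cross ratios, it can be set up for Hitchin currents (Section 4). The contribution of a triangle is then no longer constant. We compare it with the contributions of the projections of the limit curve to the two-dimensional quotients used by Fock and Goncharov [FG]. The new step is to interpolate between these projections by Bernstein polynomials and apply Stokes' theorem on a simplex (Section 6). This use of Stokes' theorem was suggested by Ivanov's argument for Finsler discs [Iv]. The boundary terms cancel over the surface (Section 7). What remains is an average of rank-one integrals, each at least its Bridgeman–Dumas value by Gibbs' inequality.

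## 2. Setting and the exact formula

Throughout, $m=d-1$ and $m'=d'-1$. Objects attached to $\sigma$ carry a prime. Arcs $(a,b)$ of $\partial\Gamma$ run counterclockwise. A triple of distinct points is *positive* if it is in counterclockwise order.

### 2.1. Facts about Hitchin representations

Let $\rho\in\mathcal H_d(S)$. By Labourie [La1], $\rho$ is discrete and faithful. For $\gamma\ne1$, the element $\rho(\gamma)$ is diagonalizable over $\mathbb R$ with eigenvalues of distinct moduli. There is a continuous equivariant map $\xi=(\xi^1,\dots,\xi^{d-1})$ from $\partial\Gamma$ to complete flags in $\mathbb R^d$, with the following properties whenever $k=k_1+\dots+k_r\le d$.

* **(F1)** If $x_1,\dots,x_r$ are distinct, the sum $\xi^{k_1}(x_1)+\dots+\xi^{k_r}(x_r)$ is direct.
* **(F2)** If the $x_i$ tend to $x$ and remain distinct, this sum tends to $\xi^k(x)$.

Here $\xi^0=0$ and $\xi^d=\mathbb R^d$. The contragredient representation $\rho^*$ is Hitchin, and its flags are the annihilators of those of $\rho$.

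Let $\tilde\xi(y)$ be a unit vector in $\xi^1(y)$, and let $\varphi_x$ be a linear form with kernel $\xi^m(x)$. For $y\neq x$, put
$$u_x(y)=\log|\varphi_x(\tilde\xi(y))|.$$
The Liouville current [BCLS] is the $\Gamma$-invariant measure on oriented geodesics such that, for $x_1,x_2,x_3,x_4$ in cyclic order,
$$2\,\omega_\rho([x_1,x_2]\times[x_3,x_4])=u_{x_3}(x_1)+u_{x_4}(x_2)-u_{x_4}(x_1)-u_{x_3}(x_2).\tag{1}$$
By (1), reversing the orientation of geodesics takes $\omega_\rho$ to $\omega_{\rho^*}$. Also, the geodesics with a given endpoint form a null set. The intersection number $i(\omega_\rho,\omega_\sigma)$ is the $\omega_\rho\times\omega_\sigma$-mass of the space of crossing pairs of oriented geodesics, modulo $\Gamma$.

### 2.2. The lamination

Fix a geodesic pants decomposition of $S$ and orient its curves. In each pair of pants, join each two boundary components by a geodesic that spirals onto them in the direction of their orientations. This standard construction gives a maximal lamination $\lambda$ with finitely many leaves and $2|\chi(S)|$ complementary ideal triangles. From now on, *triangle* and *leaf* refer to the lift of $\lambda$ to $\mathbb H^2$. The group $\Gamma$ acts freely on triangles and on their sides.

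Let $\Lambda\subset\partial\Gamma$ be the set of vertices of triangles. Each $a\in\Lambda$ is the forward endpoint of a lifted pants curve. Let $\gamma_a$ be the generator of its stabilizer for which $a$ is attracting. Our choice of spiralling has the following consequence.

> **(L)** In the upper half-plane with $a=\infty$ and $\gamma_a(z)=e^\ell z$, the triangles with vertex $a$ form two bi-infinite chains, one on each side of the imaginary axis. Consecutive triangles share a vertical side. The map $\gamma_a$ shifts each chain two steps away from the axis.

### 2.3. Projections to projective lines

Fix a positive triple $(a,b,c)$. For a triple $K=(K_a,K_b,K_c)$ of nonnegative integers, write
$$|K|=K_a+K_b+K_c,\qquad K!=K_a!\,K_b!\,K_c!,\qquad \xi^K=\xi^{K_a}(a)+\xi^{K_b}(b)+\xi^{K_c}(c).$$
Let $e_a,e_b,e_c$ be the unit triples.

If $|I|=m-1$, then $\mathbb R^d/\xi^I$ is two-dimensional. Define $\pi_I:\partial\Gamma\to\mathbb P(\mathbb R^d/\xi^I)$ by
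$$\pi_I(y)=\begin{cases}(\xi^I+\xi^1(y))/\xi^I,& y\notin\{a,b,c\},\\ \xi^{I+e_y}/\xi^I,& y\in\{a,b,c\}.\end{cases}$$

**Lemma 3.** *The map $\pi_I$ is a homeomorphism.*

*Proof.* By (F1), $\pi_I$ is well defined, and the images of two distinct points span the quotient. Thus $\pi_I$ is injective. It is clearly continuous off $\{a,b,c\}$.

As $y\to a$, (F2) gives $\xi^{I_a}(a)+\xi^1(y)\to\xi^{I_a+1}(a)$. By (F1), the limit meets $\xi^{I_b}(b)+\xi^{I_c}(c)$ trivially, so $\xi^I+\xi^1(y)\to\xi^{I+e_a}$. The same argument applies at $b$ and $c$. A continuous injection between circles is a homeomorphism. ∎

Let $t_I:\partial\Gamma\to\mathbb R\cup\{\infty\}$ be $\pi_I$ written in the projective coordinate for which
$$t_I(a)=0,\qquad t_I(b)=1,\qquad t_I(c)=\infty.$$
It maps $(a,b)$ increasingly onto $(0,1)$. Replacing $(a,b,c)$ by $(b,c,a)$, and relabelling $I$ accordingly, replaces $t_I$ by $1-1/t_I$. In the same way, $\sigma$ gives maps $t'_J$ for $|J|=m'-1$.

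### 2.4. The formula

Let $\Delta$ be the simplex $\{p_a,p_b,p_c\ge0,\ p_a+p_b+p_c=1\}$. The Bernstein polynomials on $\Delta$ are
$$B_K(p)=\frac{|K|!}{K!}\,p_a^{K_a}p_b^{K_b}p_c^{K_c}.$$
Those of any fixed degree sum to $1$. For $|I|=m-1$ and $|J|=m'-1$, put
$$w_{IJ}=2\int_\Delta B_IB_J\,dp_a\,dp_b=\frac{2\,(m-1)!\,(m'-1)!\,(I+J)!}{(m+m')!\;I!\;J!}.$$
These weights are positive, sum to $1$, and are invariant under permuting $a,b,c$.

For $x,y\in(0,1)$, let
$$h(x,y)=x\log\frac xy+(1-x)\log\frac{1-x}{1-y}$$
be the relative entropy. Gibbs' inequality says that $h(x,y)\ge0$, with equality only if $x=y$. Define
$$D(\rho,\sigma)=\sum_{(a,b,c)}\ \sum_{I,J}w_{IJ}\int_a^b h(t'_J,t_I)\,\frac{dt'_J}{t'_J(1-t'_J)}\ \ge0 .$$
The first sum has $6|\chi(S)|$ terms: we take one triangle from each $\Gamma$-orbit, and the three positive orderings of its vertices. Integrals over arcs are Stieltjes integrals.

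**Theorem 4.** *For all $\rho\in\mathcal H_d(S)$ and $\sigma\in\mathcal H_{d'}(S)$,*
$$\frac{i(\omega_\rho,\omega_\sigma)}{(d-1)(d'-1)}=\pi^2|\chi(S)|+\frac{D(\rho,\sigma)+D(\rho^*,\sigma)+D(\rho,\sigma^*)+D(\rho^*,\sigma^*)}{8}.$$

## 3. The triangle integral

Let $(a,b,c)$ be any positive triple in $\Lambda$. It need not span a triangle of the lamination.

Call a triple $u=(u_a,u_b,u_c)$ of continuous functions on $\partial\Gamma\setminus\{a,b,c\}$ *admissible* if the following conditions and their cyclic permutations hold.

* **(A1)** The function $u_b-u_c$ extends continuously to $a$, and decreases along the arc from $c$ through $a$ to $b$.
* **(A2)** If $y$ is not fixed by $\gamma_a$, then as $n\to+\infty$ the sequence $(u_b-u_c)(\gamma_a^ny)$ converges exponentially fast, and $(u_a-u_c)(\gamma_a^ny)=O(n)$.

Adding a common continuous function to the three entries will affect nothing below. We use two examples:
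$$u^\rho=(u_a,u_b,u_c)\ \text{ as in §2.1},\qquad u^I=(\log|t_I|,\ \log|1-t_I|,\ 0).$$
Up to adding a common function, both are compatible with cyclic relabelling.

To relate them, for each $|K|=m$ choose a linear form $\varphi_K$ with kernel $\xi^K$, taking $\varphi_{me_x}=\varphi_x$. Set
$$v_K(y)=\log|\varphi_K(\tilde\xi(y))|.$$
The forms $\varphi_{I+e_a},\varphi_{I+e_b},\varphi_{I+e_c}$ descend to $\mathbb R^d/\xi^I$, where they vanish at the points $0,1,\infty$ respectively. Writing $\doteq$ for equality up to an additive constant, we obtain
$$v_{I+e_a}-v_{I+e_c}\doteq\log|t_I|,\qquad v_{I+e_b}-v_{I+e_c}\doteq\log|1-t_I|.\tag{2}$$
Telescoping gives, for $u^\rho$,
$$u_a-u_c\doteq\sum_{I:\,I_b=0}\log|t_I|,\qquad u_b-u_c\doteq\sum_{I:\,I_a=0}\log|1-t_I|.\tag{3}$$

**Lemma 5.** *The triples $u^I$ and $u^\rho$ are admissible.*

*Proof.* By (3) and cyclic symmetry, it is enough to check (A1) and (A2) for $u^I$ at $a$. Condition (A1) holds because $t_I$ increases from $-\infty$ to $1$ on the arc in question.

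For (A2), let $g$ be a matrix representing $\rho(\gamma_a)$. Then $t_I(\gamma_a^ny)$ is a constant times
$$\varphi_{I+e_a}(g^n\tilde\xi(y))\big/\varphi_{I+e_c}(g^n\tilde\xi(y)).$$
The numerator and denominator are nonzero for large $n$. Each is a linear combination of the $n$-th powers of the eigenvalues of $g$, which have distinct moduli. Hence $|t_I(\gamma_a^ny)|\sim C\kappa^n$ for some $C,\kappa>0$. Since $t_I(\gamma_a^ny)\to t_I(a)=0$, we have $\kappa<1$. This gives (A2). ∎

For admissible $u$, define
$$k_a=(u_b-u_c)(a),\quad k_b=(u_c-u_a)(b),\quad k_c=(u_a-u_b)(c),\qquad \tau(u)=k_a+k_b+k_c.$$
The number $\tau(u)$ is unchanged if constants are added to the entries. For $u^I$, all three $k$'s vanish. Passing from $\rho$ to $\rho^*$ exchanges $u_x(y)$ and $u_y(x)$, if the $\varphi_x$ have unit norm. Therefore
$$\tau(u^I)=0,\qquad \tau(u^{\rho^*})=-\tau(u^\rho).\tag{4}$$

On the arc $(a,b)$, put
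$$X=k_a-(u_b-u_c),\qquad Y=(u_c-u_a)-k_b.$$
Thus $X$ increases from $0$, and $Y$ decreases to $0$. For two admissible triples $u,u'$, define
$$A_{ab}(u,u')=\int_a^b\bigl(Y\,dX'-X\,dY'\bigr).$$
Both terms are nonnegative. They are finite by (A2): the arc between $\gamma_a^{n+1}y$ and $\gamma_a^ny$ contributes $O(n\kappa^n)$ for some $\kappa<1$, and similarly near $b$. Define $A_{bc}$ and $A_{ca}$ by cyclic permutation, and let
$$A=A_{ab}+A_{bc}+A_{ca}.$$
When $a,b,c$ are the vertices of a triangle $T$, we write $A_T$ and $\tau_T$.

For $u^\rho$, formula (1) says that
$$X(y)=2\,\omega_\rho([a,y]\times[b,c]),\qquad Y(y)=2\,\omega_\rho([y,b]\times[c,a]).\tag{5}$$

For $u^I$, we have $X=-\log(1-t_I)$ and $Y=-\log t_I$. Let $u'^J$ be the corresponding triple for $\sigma$, and write $t=t_I$, $t'=t'_J$. Then
$$A_{ab}(u^I,u'^J)=\int_a^b\frac{-t'\log t-(1-t')\log(1-t)}{t'(1-t')}\,dt'
=\frac{\pi^2}3+\int_a^b h(t',t)\frac{dt'}{t'(1-t')},\tag{6}$$
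because
$$\int_0^1\Bigl(\frac{-\log x}{1-x}+\frac{-\log(1-x)}{x}\Bigr)dx=2\zeta(2)=\frac{\pi^2}{3}.$$

## 4. Decomposing the intersection number over triangles

Call a point of $\partial\Gamma$ *generic* if it is not an endpoint of a leaf. Only countably many points are not generic. The vertices of a triangle cut $\partial\Gamma$ into three open arcs, which we call the arcs of the triangle.

**Lemma 6.** *Given distinct generic points $x,y,z$, exactly one triangle has one of them in each of its arcs.*

*Proof.* Let $L$ be the geodesic from $x$ to $y$. A leaf crossing $L$ either separates $x$ from $\{y,z\}$ or separates $y$ from $\{x,z\}$. Call these leaves of type $x$ and type $y$. Along $L$, all crossings of type $x$ precede all crossings of type $y$. The crossings of each type form a closed subset of $L$, since the lamination is closed and $x,y,z$ are generic.

Both types occur. Indeed, $x$ is not a vertex, so $L$ crosses leaves arbitrarily near $x$. Both endpoints of these leaves tend to $x$, since otherwise a subsequence would converge to a leaf ending at $x$. So these leaves are eventually of type $x$. The same argument applies to $y$.

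There is therefore a last crossing of type $x$ and a first crossing of type $y$. The segment between them lies in a triangle having these two leaves as sides. This triangle has the required property.

If $T\ne T'$ are triangles, one arc of $T$ contains two arcs of $T'$. This proves uniqueness. ∎

**Proposition 7.** *With $T$ ranging over the triangles modulo $\Gamma$,*
$$i(\omega_\rho,\omega_\sigma)=\frac18\sum_{r\in\{\rho,\rho^*\}}\ \sum_{s\in\{\sigma,\sigma^*\}}\ \sum_TA_T(u^r,u^s).$$
*Here and below, the sum over $(r,s)$ has four terms, even if a representation is self-dual.*

*Proof.* Let $C_T$ be the set of crossing pairs of geodesics whose four endpoints meet all three arcs of $T$. Almost every crossing pair has four generic endpoints. Each of the four triples among them determines a triangle by Lemma 6. A triangle whose arcs contain the endpoints in the pattern $(2,1,1)$ is determined by exactly two of these triples. So almost every crossing pair lies in exactly two of the sets $C_T$. Unfolding gives
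$$2\,i(\omega_\rho,\omega_\sigma)=\sum_{T\bmod\Gamma}(\omega_\rho\times\omega_\sigma)(C_T).\tag{7}$$

Let $(a,b,c)$ be the vertices of $T$, and consider pairs with two endpoints $y_1<y_2$ in $(a,b)$ and one in each other arc. Such a pair crosses exactly when $y_1$ is joined to $(b,c)$ and $y_2$ is joined to $(c,a)$.

The $\omega_\rho$-mass of the geodesics joining disjoint arcs $P$ and $Q$, in either direction, is $(\omega_\rho+\omega_{\rho^*})(P\times Q)$. The same holds for $\sigma$. By (5), the pairs whose second geodesic has the endpoint $y_1$ have mass $\frac14\sum_{r,s}\int_a^b Y^r\,dX^s$. Those whose second geodesic has the endpoint $y_2$ have mass $-\frac14\sum_{r,s}\int_a^b X^r\,dY^s$.

Summing over the three arcs gives $(\omega_\rho\times\omega_\sigma)(C_T)=\frac14\sum_{r,s}A_T(u^r,u^s)$. Now apply (7). ∎

## 5. The triangle integral as a regularized area

We next express $A$ as a mixed signed area of the unbounded plane curves $(u_a-u_c,\,u_b-u_c)$ and $(u'_a-u'_c,\,u'_b-u'_c)$. For $u^I$, this curve bounds the amoeba of a line, whose relation to $\zeta(2)$ is explained by Passare [Pa].

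A *decorated vertex* $\hat a$ is a point $a\in\Lambda$ together with an arc $(a^-,a^+)\ni a$ whose closure misses the repelling fixed point of $\gamma_a$. Put $a_n^\pm=\gamma_a^na^\pm$. The group $\Gamma$ acts on decorated vertices.

Let $F$ be a finite set of distinct vertices, each with a decoration. Let $f,g$ be continuous on $\partial\Gamma\setminus F$, with $g$ locally of bounded variation. For large $n$, the arcs $[x_n^-,x_n^+]$, $x\in F$, are disjoint, and we define
$$\langle f,g\rangle_n^F=\int_{\partial\Gamma\setminus\bigcup_{x\in F}(x_n^-,x_n^+)}f\,dg\ +\ \sum_{x\in F}\frac{f(x_n^-)+f(x_n^+)}2\,\bigl(g(x_n^+)-g(x_n^-)\bigr).$$
This pairing is bilinear, and it vanishes if either argument is constant.

For admissible $u,u'$ and $F=\{\hat a,\hat b,\hat c\}$, set
$$M_n(u,u')=\langle u_a-u_c,\,u'_b-u'_c\rangle^F_n-\langle u_b-u_c,\,u'_a-u'_c\rangle^F_n .$$
Expanding shows that $M_n$ is the sum of $\langle u_a,u'_b-u'_c\rangle_n^F$ and its cyclic permutations. In particular, it is cyclically symmetric.

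**Lemma 8.** *For any choice of decorations, $M_n(u,u')\to A(u,u')+\tau(u)\tau(u')$.*

*Proof.* On $(a,b)$ we have $u_a-u_c=-(Y+k_b)$ and $u_b-u_c=k_a-X$. So the integrand of $M_n$ there is
$$(Y+k_b)\,dX'+(k_a-X)\,dY'.$$
Its integral over $[a_n^+,b_n^-]$ is
$$A_{ab}(u,u')+k_b\,X'(b_n^-)-k_a\,Y'(a_n^+)+o(1).$$
The other two arcs give the cyclic permutations of this expression.

By (A2), the term of $M_n$ coming from the gap at $a$ is
$$-k_a\bigl[(u'_a-u'_c)(a_n^+)-(u'_a-u'_c)(a_n^-)\bigr]+o(1),$$
since each error is the product of an $O(n)$ factor and an exponentially small one.

Now collect the coefficient of $k_a$. The arc $(a,b)$ contributes $k'_b+(u'_a-u'_c)(a_n^+)$. The arc $(c,a)$ contributes $k'_c-(u'_a-u'_b)(a_n^-)$. Together with the gap term, these sum to
$$k'_b+k'_c+(u'_b-u'_c)(a_n^-),$$
which tends to $\tau(u')$. By symmetry, the coefficients of $k_b$ and $k_c$ have the same limit. ∎

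## 6. Reduction to rank one

We first define the boundary terms. Let $\hat a,\hat b$ be decorated vertices with $a\ne b$. For $0\le k\le m$, let $v_k=\log|\varphi_k(\tilde\xi(\cdot))|$, where $\varphi_k$ has kernel $\xi^{m-k}(a)+\xi^k(b)$. Put
$$\beta_{ab}(q)=\sum_{k=0}^m\binom mk(1-q)^{m-k}q^k\,v_k,\qquad 0\le q\le1,$$
and define $\beta'_{ab}$ in the same way from $\sigma$. Set
$$E_n(\hat a,\hat b)=\int_0^1\Bigl\langle\beta_{ab}(q)-\tfrac12(v_0+v_m),\ \partial_q\beta'_{ab}(q)\Bigr\rangle_n^{\{\hat a,\hat b\}}dq.$$

The two arguments of the pairing are linear combinations, with coefficients polynomial in $q$, of the differences $v_k-v_{k+1}$ and $v'_k-v'_{k+1}$. By (2), applied with any third point, each such difference is $\log|t/(1-t)|$ up to a constant, where $t$ is a homeomorphism sending $a,b$ to $0,1$. So these differences are continuous and monotone on each component of $\partial\Gamma\setminus\{a,b\}$.

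Thus $E_n$ is defined for large $n$. It does not depend on the scaling of the linear forms or of the vectors $\tilde\xi(y)$. The substitution $q\mapsto1-q$ and the equivariance of the limit maps give
$$E_n(\hat b,\hat a)=-E_n(\hat a,\hat b),\qquad E_n(\gamma\hat a,\gamma\hat b)=E_n(\hat a,\hat b)\quad(\gamma\in\Gamma).\tag{8}$$

**Proposition 9.** *Let $(a,b,c)$ be any positive triple in $\Lambda$, with any decorations. Then the limit*
$$R(a,b,c)=\lim_{n\to\infty}\bigl(E_n(\hat a,\hat b)+E_n(\hat b,\hat c)+E_n(\hat c,\hat a)\bigr)$$
*exists, and*
$$mm'\sum_{I,J}w_{IJ}\,A(u^I,u'^J)=A(u^\rho,u^\sigma)+\tau(u^\rho)\tau(u^\sigma)+2R(a,b,c).\tag{9}$$
*In particular, the limit does not depend on the decorations.*

*Proof.* Write $u=u^\rho$, $u'=u^\sigma$ and $\langle\cdot,\cdot\rangle=\langle\cdot,\cdot\rangle_n^{\{\hat a,\hat b,\hat c\}}$. For $p\in\Delta$, define functions on $\partial\Gamma\setminus\{a,b,c\}$ by
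$$\beta(p)=\sum_{|K|=m}B_K(p)\,v_K,\qquad\beta'(p)=\sum_{|K|=m'}B_K(p)\,v'_K.$$
At the corner $e_x$ of $\Delta$, we have $\beta=u_x$. On the side from $e_a$ to $e_b$, the map $\beta$ restricts to $\beta_{ab}$, and similarly on the other sides.

Use $(p_a,p_b)$ as coordinates, with $p_c=1-p_a-p_b$, and write $\partial_a,\partial_b$ for the partial derivatives. Differentiating and using (2),
$$\partial_a\beta=m\sum_{|I|=m-1}B_I\,(v_{I+e_a}-v_{I+e_c})\doteq m\sum_IB_I\log|t_I|,$$
$$\partial_b\beta=m\sum_{|I|=m-1}B_I\,(v_{I+e_b}-v_{I+e_c})\doteq m\sum_IB_I\log|1-t_I|.$$
The omitted constants depend on $p$ but not on the point of $\partial\Gamma$, so they do not affect the pairing. The same formulas hold for $\beta'$.

Consider the real polynomial $1$-form on $\Delta$
$$\alpha=\langle\beta-u_c,\partial_a\beta'\rangle\,dp_a+\langle\beta-u_c,\partial_b\beta'\rangle\,dp_b .$$
Its exterior derivative is
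$$d\alpha=\bigl(\langle\partial_a\beta,\partial_b\beta'\rangle-\langle\partial_b\beta,\partial_a\beta'\rangle\bigr)\,dp_a\wedge dp_b
=mm'\sum_{I,J}B_IB_J\,M_n(u^I,u'^J)\,dp_a\wedge dp_b.$$
By Stokes' theorem,
$$2\int_{\partial\Delta}\alpha=mm'\sum_{I,J}w_{IJ}\,M_n(u^I,u'^J),\tag{10}$$
where $\partial\Delta$ is traversed in the order $e_a,e_b,e_c$.

On the side from $e_a$ to $e_b$, write
$$\beta-u_c=\bigl(\beta-\tfrac12(u_a+u_b)\bigr)+\bigl(\tfrac12(u_a+u_b)-u_c\bigr).$$
The first summand contributes the integral defining $E_n(\hat a,\hat b)$, except that the pairing has an extra gap at $c$. The finitely many differences $v_k-v_{k+1}$ and $v'_k-v'_{k+1}$ are continuous and monotone near $c$, so this gap changes the integral by $o(1)$. Hence
$$\int_{e_a}^{e_b}\alpha=E_n(\hat a,\hat b)+\bigl\langle\tfrac12(u_a+u_b)-u_c,\ u'_b-u'_a\bigr\rangle+o(1).$$

Treat the other two sides in the same way. Put $f=u_a-u_c$ and $g=u_b-u_c$, and define $f',g'$ likewise. The three explicit pairings sum to
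$$\tfrac12\langle f+g,\,g'-f'\rangle-\tfrac12\langle g,g'\rangle+\tfrac12\langle f,f'\rangle=\tfrac12\bigl(\langle f,g'\rangle-\langle g,f'\rangle\bigr)=\tfrac12M_n(u,u').$$
So (10) becomes
$$mm'\sum_{I,J}w_{IJ}M_n(u^I,u'^J)=M_n(u,u')+2\bigl(E_n(\hat a,\hat b)+E_n(\hat b,\hat c)+E_n(\hat c,\hat a)\bigr)+o(1).$$
Let $n\to\infty$, and use Lemma 8 together with $\tau(u^I)=0$. ∎

## 7. The boundary terms cancel

Vertices have nontrivial stabilizers, so they cannot be decorated equivariantly. The cancellation therefore needs an argument, which uses property (L).

**Proposition 10.** *The sum of $R(a,b,c)$ over the triangles modulo $\Gamma$ is zero.*

*Proof.* We work in the vector space of real sequences, defined for large $n$, modulo sequences tending to zero. Let $E(\hat a,\hat b)$ be the class of $E_n(\hat a,\hat b)$. For two decorations $\hat a_1,\hat a_2$ of the same vertex $a$, put
$$\delta(\hat a_1,\hat a_2)=E(\hat a_1,\hat b)-E(\hat a_2,\hat b),\qquad b\ne a.$$

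This class does not depend on $\hat b$. Indeed, if $a,b,c$ are distinct, Proposition 9 and antisymmetry show that $E(\hat a,\hat b)+E(\hat b,\hat c)-E(\hat a,\hat c)$ is independent of the decoration of $a$. So $\hat b$ and $\hat c$ give the same value of $\delta$. Two decorations of the same point $b$ can be compared through a third point $c$.

It follows that $\delta$ is $\Gamma$-invariant and that
$$\delta(\hat a_1,\hat a_2)+\delta(\hat a_2,\hat a_3)=\delta(\hat a_1,\hat a_3).$$

Decorate one vertex in each $\Gamma$-orbit, and from now on use only $\Gamma$-translates of these decorations. The allowed decorations of $a$ form a single $\langle\gamma_a\rangle$-orbit. Hence there is a class $\varepsilon_a$ such that
$$\delta(\hat a,\gamma_a^{\pm1}\hat a)=\pm\varepsilon_a\quad\text{for every allowed }\hat a.\tag{11}$$

A *corner* is a pair $(T,a)$, where $a$ is a vertex of the triangle $T$. Since $\Gamma$ acts freely on corners, we can assign an allowed decoration $\hat a_T$ to each corner equivariantly. The sum in the proposition, regarded as a constant sequence, has class
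$$\Sigma=\sum_{T\bmod\Gamma}\bigl(E(\hat a_T,\hat b_T)+E(\hat b_T,\hat c_T)+E(\hat c_T,\hat a_T)\bigr).$$

Each $\Gamma$-orbit of sides occurs twice in this sum. By (8), we may represent the two occurrences by the side from $a$ to $b$ of a triangle $T$ and the side from $b$ to $a$ of the adjacent triangle $T'$. Together they contribute
$$E(\hat a_T,\hat b_T)+E(\hat b_{T'},\hat a_{T'})=\delta(\hat a_T,\hat a_{T'})+\delta(\hat b_{T'},\hat b_T).$$
Therefore
$$\Sigma=\sum_{(T,a)\bmod\Gamma}\delta(\hat a_T,\hat a_{T^-}),$$
where $T^-$ is the neighbour of $T$ across the side that leaves $a$ in the positive orientation of $\partial T$.

Fix $a$ and use the picture in (L). There $T^-$ is the left-hand neighbour of $T$. Modulo $\gamma_a$, each of the two chains has two corners at $a$. Their contributions add up to $\delta(\hat a_T,\hat a_{T^{--}})$, for any $T$ in that chain. In the right-hand chain $T^{--}=\gamma_a^{-1}T$, and in the left-hand chain $T^{--}=\gamma_aT$. By (11), the two chains contribute $-\varepsilon_a$ and $+\varepsilon_a$. Hence $\Sigma=0$. ∎

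## 8. Proofs of the theorems

**Proof of Theorem 4.** Sum (9) over the $2|\chi(S)|$ triangles modulo $\Gamma$. The terms $R$ cancel by Proposition 10. Apply (6) to each of the three arcs of each triangle, and use $\sum w_{IJ}=1$. This gives
$$\sum_T\bigl(A_T(u^\rho,u^\sigma)+\tau_T(u^\rho)\,\tau_T(u^\sigma)\bigr)=mm'\bigl(2\pi^2|\chi(S)|+D(\rho,\sigma)\bigr).$$
Add the four versions of this identity for $(r,s)\in\{\rho,\rho^*\}\times\{\sigma,\sigma^*\}$. By (4), the products of the $\tau$'s cancel. By Proposition 7, we are left with
$$8\,i(\omega_\rho,\omega_\sigma)=mm'\Bigl(8\pi^2|\chi(S)|+\sum_{r,s}D(r,s)\Bigr),$$
as claimed. ∎

**Proof of Theorem 1.** The inequality follows from Theorem 4, since $D\ge0$.

Suppose that equality holds. Then $D(\rho,\sigma)=0$. Fix a triangle with positively ordered vertices $(a,b,c)$. Every weight $w_{IJ}$ is positive, and the measure $dt'_J$ has full support in $(a,b)$. By continuity and the equality case of Gibbs' inequality, $t_I=t'_J$ on $(a,b)$ for all $I,J$. Cyclic relabelling changes all these coordinates by the same Möbius map, so the same conclusion holds on the other two arcs. Thus all $t_I$ and all $t'_J$ equal a single homeomorphism $t:\partial\Gamma\to\mathbb R\cup\{\infty\}$.

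Let $\psi_k=\varphi_{(k,0,m-k)}$ for $0\le k\le m$. Along the curve $\xi^1$, the ratio $\psi_{k+1}/\psi_k$ is a nonzero constant times $t_{(k,0,m-1-k)}=t$. After rescaling the forms, $\psi_k/\psi_0=t^k$ along $\xi^1$. Since $1,t,\dots,t^m$ are linearly independent, the $\psi_k$ are coordinates on $\mathbb R^d$. In these coordinates,
$$\xi^1(y)=[1:t(y):\dots:t(y)^m].\tag{12}$$

So $\rho(\Gamma)$ preserves the rational normal curve. The stabilizer of this curve in $\mathrm{PGL}_d(\mathbb R)$ is the irreducible copy of $\mathrm{PGL}_2(\mathbb R)$, acting on the parameter by Möbius maps. By equivariance,
$$j(\gamma)=t\circ\gamma\circ t^{-1}$$
is a Möbius map for each $\gamma\in\Gamma$. It preserves orientation because $\gamma$ does, and $\rho=\iota_d\circ j$ in these coordinates. The representation $j$ is discrete and faithful because $\rho$ is. The same argument applies to $\sigma$ with the same map $t$, so $\sigma$ is conjugate to $\iota_{d'}\circ j$.

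Conversely, suppose that $\rho=\iota_d\circ j$ and $\sigma=\iota_{d'}\circ j$. Given a positive triple $(a,b,c)$, let $t$ be the boundary map of $j$, normalized to send $a,b,c$ to $0,1,\infty$. Then (12) holds in suitable coordinates, and $\xi$ consists of the osculating flags of this curve. Linear forms correspond to polynomials of degree at most $m$ in $t$, and $\varphi_K$ corresponds to a multiple of $t^{K_a}(1-t)^{K_b}$. Hence every $t_I$ equals $t$, and likewise every $t'_J$. Since $\iota_d$ and $\iota_{d'}$ are self-dual, the same holds for $\rho^*$ and $\sigma^*$. All four terms $D$ in Theorem 4 vanish, so equality holds. ∎
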